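\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Sets of directions]{Critical sets of directions for the boundedness of separately subharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how large a set $D$ of complex directions in $\C^n$ must be in order that every function which is subharmonic on the lines with directions in $D$ be locally bounded above, and hence upper semicontinuous. We show that the critical Hausdorff dimension is $2n-3$: every Borel set of larger dimension has this property, and some sets of dimension $2n-3$ do not. No finite set has it. For functions in $\C^2$ that are also continuous on each of the lines we find the exact condition, namely that $D$ is not contained in a circle of the Riemann sphere. In this class four directions with nonreal cross ratio are enough, and three never are. The first result follows from an abstract theorem on families of real $k$-planes, which also applies in the quaternionic and calibrated geometries.
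\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\C^n$ be open, $n\geq2$, and let $D\subset\PP^{n-1}$ be a set of complex lines through the origin. The translates of these lines will be called \emph{$D$-lines}. We say that $u:\Omega\to[-\infty,\infty)$ is \emph{$D$-subharmonic} if
\begin{equation}\label{eq-D}
u|_{\Omega\cap(x+\ell)}\ \text{ is subharmonic for all }x\in\Omega\text{ and }\ell\in D.
\end{equation}
Subharmonic functions are allowed to be identically $-\infty$ on a component. No joint regularity of $u$ is assumed, not even measurability.

The problem is to decide for which $D$ condition (\ref{eq-D}) forces $u$ to be upper semicontinuous. When $D$ spans $\C^n$ this is equivalent to $u$ being locally bounded above, and $u$ is then subharmonic in any linear coordinates whose axes belong to $D$. Wiegerinck \cite{Wi} showed that the coordinate axes alone are not enough. Our first theorem gives the critical dimension of $D$.

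\begin{theorem}[critical dimension]\label{th-dim}
Let $n\geq2$.
\begin{enumerate}
\item If $D\subset\PP^{n-1}$ is a Borel set of Hausdorff dimension greater than $2n-3$, then every $D$-subharmonic function is upper semicontinuous. It is enough that $D$ have positive Hausdorff measure for the gauge $h(r)=r^{2n-3}\left(\ln\frac1r\right)^{-\sigma}$ with some $\sigma>2$.
\item For the set $D=\{[z]:\operatorname{Im}z_1\bar z_2=0\}$, which has positive $(2n-3)$-dimensional measure, there is a $D$-subharmonic function that is not locally bounded above.
\end{enumerate}
\end{theorem}

Thus in $\C^2$ any snowflake arc of directions is sufficient, while a circle of directions is not. For functions that are continuous along the lines, circles are the only obstruction.

\begin{theorem}[four directions]\label{th-four}
For $D\subset\PP^1$ the following are equivalent:
\begin{enumerate}
\item every $D$-subharmonic function whose restriction to each $D$-line is continuous is upper semicontinuous;
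\item $D$ is not contained in a circle of the Riemann sphere, that is, $D$ contains four points with nonreal cross ratio.
\end{enumerate}
For every $n\geq2$, property (1) holds for the finite set $D_n\subset\PP^{n-1}$ of lines spanned by the nonzero vectors of $\{0,1\}\times\{0,1,i\}^{n-1}$.
\end{theorem}

The continuity assumption cannot be exchanged for finitely many additional directions.

\begin{theorem}[finite sets of directions]\label{th-finite}
For every $n\geq 2$ and every finite set $D\subset\PP^{n-1}$ there is a $D$-subharmonic function on a ball that is not locally bounded above.
\end{theorem}

We do not characterize the infinite sets of dimension at most $2n-3$ that are sufficient for general functions, and we make no claim that the exponent $2$ in the gauge, or the size of $D_n$ for $n\geq3$, is optimal.

\subsection{Relation to other results in the literature}

Lelong \cite{Le} and Avanissian \cite{Av} proved that a separately subharmonic function is subharmonic if it is locally bounded above. Arsove \cite{Ar} replaced boundedness by the existence of an integrable majorant, and Armitage and Gardiner \cite{ArGa} by the integrability of a power of $\ln^+u^+$. Wiegerinck's example \cite{Wi} shows that some hypothesis is needed; see also the recent examples of Kalantar \cite{Ka}. These positive results keep the directions fixed and restrict the growth of $u$. We impose no growth condition and vary the directions.

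The extreme case $D=\PP^{n-1}$ is the question, going back to Lelong, of whether semicontinuity can be omitted from the definition of a plurisubharmonic function. It is contained in Theorem \ref{th-dim}. The closest earlier result is due to Kosi\'nski, Martel and Ransford \cite{KoMaRa}, who discuss that question and prove that a family of continuous plurisubharmonic functions which is locally bounded above in each variable separately is locally bounded above. Their theorem rules out a plurisubharmonic version of Wiegerinck's series, but it does not apply to a general function satisfying (\ref{eq-D}). We know of no previous results for sets of directions between the coordinate axes and all of $\PP^{n-1}$.

The proof of Theorem \ref{th-dim} iterates a projection estimate, obtained by the Fourier method of Falconer \cite{Fa}, on superlevel sets of $u$. Near the critical dimension the gain at each step is weaker than any power. Iterations with so small a gain were carried out by Domar \cite{Do} for subharmonic functions, and by Korobenko, Rios, Sawyer and Shen \cite{KoRiSaSh} for infinitely degenerate equations. Theorem \ref{th-four} is topological. It uses a variant of Moore's argument on triods \cite{Mo} and a theorem of Banakh, Jab\l o\'nska and Jab\l o\'nski \cite{BaJaJa} on sums of continua. Both of our counterexamples follow Wiegerinck's plan of summing a series that has finitely many nonzero terms on each line, and the work lies in constructing the terms.

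\subsection{The abstract setting}

Let $2\leq k<N$ and $d=N-k$, and let $G(k,N)$ be the Grassmannian of $k$-dimensional subspaces of $\R^N$. For $\G\subset G(k,N)$ we call $u$ \emph{$\G$-subharmonic} if it is subharmonic on every translate of every $P\in\G$. We write $\xi_P$ for the orthogonal projection of a vector $\xi$ on $P$, and $\Pi_P$ for the orthogonal projection onto $P^\perp$.

\begin{definition}[Admissible measures]\label{def-adm}
For a Borel probability measure $\mu$ on $G(k,N)$ set
\[
\omega(\delta)=\sup_{|\xi|=1}\mu\{P:|\xi_P|\leq\delta\},\qquad \eta_J=\sum_{j\geq J}2^{j(k-1)}\omega(2^{-j}).
\]
We say that $\mu$ is \emph{admissible} if
\[
\sum_{J\geq0}\eta_J=\sum_{j\geq0}(j+1)2^{j(k-1)}\omega(2^{-j})<\infty .
\]
The \emph{Favard measure} of a bounded Borel set $X\subset\R^N$ is
\[
F(X)=\int|\Pi_PX|\,d\mu(P),
\]
where $|\cdot|$ is Lebesgue measure on $P^\perp$.
\end{definition}

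The set $\{(P,\Pi_Px):P\in G(k,N),\ x\in X\}$ is analytic, hence measurable for the measure $da\,d\mu(P)$ on $\{(P,a):a\in P^\perp\}$, and $F(X)$ is its measure. If $\mu$ is admissible and $\mu(\G)=1$, then $\omega(\delta)\to0$ as $\delta\to0$. No unit vector is then orthogonal to all of $\G$, so finitely many planes of $\G$ span $\R^N$.

\begin{theorem}[abstract local boundedness]\label{th-abs}
Suppose that the Borel set $\G\subset G(k,N)$ carries an admissible probability measure. Then every $\G$-subharmonic function is locally bounded above and upper semicontinuous.
\end{theorem}

\begin{proof}
We deduce this from Lemma \ref{lem-meas} and Theorem \ref{th-max} below. Since $u$ is the decreasing limit of the functions $\max(u,-M)$, we may assume $u\geq0$. Then $u$ is Borel by Lemma \ref{lem-meas}. After a translation and a dilation, the point under consideration is the origin and $\overline{B(0,2)}\subset\Omega$. For $P\in\G$, the function $u$ is bounded on the intersection of $B(0,2)$ with any one translate of $P$. Hence the sets
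\[
\{(P,\Pi_Px):P\in\G,\ |x|<2,\ u(x)>t\}
\]
decrease to the empty set as $t\to\infty$, and $F(\{u>t\}\cap B(0,2))\to0$. Theorem \ref{th-max} gives $u\leq t$ on $B(0,1)$ for large $t$. Lemma \ref{lem-meas} now gives upper semicontinuity.
\end{proof}

\begin{corollary}\label{cor-hom}
If $\G\neq\emptyset$ is invariant under a compact subgroup of $O(N)$ that acts transitively on the unit sphere, then every $\G$-subharmonic function is upper semicontinuous.
\end{corollary}

\begin{proof}
Let $\mu$ be the invariant probability measure on the orbit of some $P_0\in\G$. By transitivity, $\omega(\delta)$ is the normalized surface measure of $\{|\xi|=1:|\xi_{P_0}|\leq\delta\}$, which is at most $C\delta^k$. So $\mu$ is admissible.
\end{proof}

The corollary covers the family of all $k$-planes, the quaternionic lines, and the Lagrangian, special Lagrangian, associative, coassociative and Cayley planes. These are basic examples in the potential theory of Harvey and Lawson \cite{HaLa}, where upper semicontinuity is part of the definition.

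\section{Preliminaries on averages and projections}

\subsection{Measurability}

Part (3) of the next lemma is classical for coordinate planes \cite{Le,Av}, and part (1) is close to a theorem of Davies \cite{Da}. We give the proof in the form we need.

\begin{lemma}\label{lem-meas}
Let $P_1,\dots,P_m$ span $\R^N$ and let $u\geq0$ be $\{P_1,\dots,P_m\}$-subharmonic.
\begin{enumerate}
\item The function $u$ is Borel.
\item If $u(p)>t$, then $\{u>t\}$ has positive Lebesgue measure in every ball centered at $p$.
\item If $u$ is locally bounded, then it is upper semicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on a relatively compact subset of $\Omega$ and take all radii small. Let $A_j^rg(x)$ be the average of $g(x+v)$ over $v\in P_j$, $|v|<r$. If $g$ is bounded and is upper semicontinuous on all translates of $P_1,\dots,P_m$, then so is $A_j^rg$, by Fatou's lemma. The averages can therefore be composed. Moreover,
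\[
|A_j^rg(x+v)-A_j^rg(x)|\leq Cr^{-1}|v|\sup|g|,\qquad v\in P_j,
\]
and this bound survives further averaging. As the planes span $\R^N$, the function $A_m^{r_m}\cdots A_1^{r_1}g$ is continuous.

By the submean inequality, the average of $|u-u(x)|$ over a ball in $x+P_j$ centered at $x$ is at most twice that of $(u-u(x))^+$. By semicontinuity on $x+P_j$, the latter tends to $0$ with the radius. Hence $A_j^rg\to g$ pointwise for $g=\arctan u$. Letting first $r_1\to0$, then $r_2\to0$, and so on, dominated convergence shows that $g$ is an iterated pointwise limit of the continuous functions $A_m^{r_m}\cdots A_1^{r_1}g$. This proves (1).

If $u$ is locally bounded, the same argument applies to $g=u$. The continuous functions in question are now all at least $u$, so $u$ is their infimum. This proves (3).

Finally, (1) and the submean inequalities give $u(p)\leq\int u(p+v)\,d\lambda(v)$, where $\lambda$ is the convolution of the normalized Lebesgue measures of the balls of radius $r$ in $P_1,\dots,P_m$. This probability measure is absolutely continuous, because the sum map $P_1\times\dots\times P_m\to\R^N$ is onto. This proves (2).
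\end{proof}

\subsection{A projection inequality}

For a continuous increasing function $h$ with $h(0)=0$, the content $M_h(X)$ is the infimum of $\sum h(\delta_j)$ over all countable covers of $X$ by balls of radii $\delta_j$. We use Frostman's lemma in the following form \cite[Section II]{Ca}. If $X\subset\R^N$ is a bounded Borel set and $M_h(X)>0$, then there is a probability measure $\nu$ supported on a compact subset of $X$ such that
\begin{equation}\label{frostman}
\nu(B(x,\delta))\leq C_N\,h(\delta)/M_h(X)\qquad\text{for all }x\text{ and }\delta>0.
\end{equation}
We write $M_{d+1}$ when $h(\delta)=\delta^{d+1}$.

\begin{lemma}\label{lem-proj}
Let $X$ be a Borel subset of a ball of radius $1$, with $\kappa=M_{d+1}(X)>0$. Then for every integer $J\geq0$,
\[
\frac1{F(X)}\leq C_N\left(2^{Jd}+\frac{\eta_J}{\kappa}\right).
\]
\end{lemma}

\begin{proof}
Assume $X\subset B(0,1)$ and take $\nu$ as in (\ref{frostman}). Fix a Schwartz function $\phi$ such that $\phi\geq1$ on $B(0,1)$ and $\hat\phi(\xi)=\int e^{-ix\cdot\xi}\phi(x)\,dx$ is supported in the unit ball. Write $\nu=\phi\nu'$, so that $0\leq\nu'\leq\nu$. By the Cauchy--Schwarz inequality,
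\[
|\hat\nu(\xi)|^2\leq C\int_{|\zeta-\xi|\leq1}|\widehat{\nu'}(\zeta)|^2\,d\zeta .
\]
If $\xi\in P^\perp$, $|\xi|\geq2^{J+1}$ and $|\zeta-\xi|\leq1$, then $|\zeta|\geq2^J$ and $|\zeta_P|\leq1$. Using $|\hat\nu|\leq1$ for the remaining $\xi$, we obtain
\[
I\equiv\int\!\!\int_{P^\perp}|\hat\nu(\xi)|^2\,d\xi\,d\mu(P)\leq C2^{Jd}+C\int_{|\zeta|\geq2^J}\omega\left(|\zeta|^{-1}\right)|\widehat{\nu'}(\zeta)|^2\,d\zeta .
\]
Majorizing the indicator of a ball by a Gaussian and applying (\ref{frostman}) gives
\[
\int_{|\zeta|\leq R}|\widehat{\nu'}|^2\leq CR^N\iint e^{-R^2|x-y|^2}d\nu'(x)\,d\nu'(y)\leq\frac{CR^{N-d-1}}\kappa=\frac{CR^{k-1}}\kappa .
\]
Summing over dyadic shells, we find $I\leq C(2^{Jd}+\eta_J/\kappa)$. We may assume this is finite. By Plancherel's theorem, for $\mu$-almost every $P$ the image of $\nu$ under $\Pi_P$ has a density $f_P\in L^2(P^\perp)$, and $1\leq|\Pi_PX|^{1/2}\|f_P\|_2$. Integrating in $P$ and applying the Cauchy--Schwarz inequality gives $1\leq CF(X)I$.
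\end{proof}

\section{The iteration and the abstract maximum principle}

\subsection{A maximum principle with exceptional planes}

The next theorem says that an upper bound which holds on all but a small proportion of the planes through a ball holds at its center.

\begin{theorem}[abstract maximum principle]\label{th-max}
Let $\mu$ be admissible and $\mu(\G)=1$. There is $\varepsilon_0=\varepsilon_0(N,\mu)>0$ such that if $u\geq0$ is $\G$-subharmonic in $B(p,1)$ and
\[
F\left(\{u>t\}\cap B(p,1)\right)<\varepsilon_0,
\]
then $u(p)\leq t$.
\end{theorem}

\begin{proof}
Suppose $u(p)>t$. For $0<\rho\leq1$ put $X_\rho=\{u>t\}\cap B(p,\rho)$ and $b(\rho)=1/F(X_\rho)$. The function $b$ is nonincreasing, and it is finite by Lemma \ref{lem-meas}(2).

Let $r>0$, $\rho+r\leq1$ and $P\in\G$, and cover $X_{\rho+r}$ by balls $B_j$ of radii $\delta_j$. Let $x\in X_\rho$. By the submean inequality, every sphere in $x+P$ with center $x$ and radius less than $r$ meets $X_{\rho+r}$. So the diameters of those $B_j$ that meet $x+P$ add up to at least $r$. In other words,
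\[
\sum_j2\delta_j\mathbf 1_{\Pi_PB_j}\geq r\qquad\text{on }\Pi_PX_\rho .
\]
Integrating over $P^\perp$, and then in $P$, gives
\[
M_{d+1}(X_{\rho+r})\geq c_N\,r\,F(X_\rho).
\]
Together with Lemma \ref{lem-proj} this yields, with $C_0$ depending only on $N$,
\begin{equation}\label{recur}
b(\rho+r)\leq C_02^{Jd}+C_0\frac{\eta_J}r\,b(\rho)\qquad\text{for all }J\geq0 .
\end{equation}
By Lemma \ref{lem-rec} below, $b(1)$ is bounded in terms of $N$ and $\mu$. This is the required lower bound for $F(X_1)$.
\end{proof}

\subsection{Proof of the recurrence estimate}

\begin{lemma}\label{lem-rec}
Let $b:(0,1]\to[0,\infty)$ be nonincreasing and satisfy (\ref{recur}) whenever $\rho,r>0$ and $\rho+r\leq1$. If $\sum\eta_J<\infty$, then $b(1)$ is bounded by a constant depending only on $C_0$, $d$ and the sequence $(\eta_J)$.
\end{lemma}

\begin{proof}
Put $r_J=2^{d+1}C_0\eta_J+2^{-J}$ and $\rho_J=\frac12+\sum_{j\geq J}r_j$, and choose $L$ with $\rho_L\leq1$. For $J\geq L$ we have
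\[
b(\rho_J)\leq C_02^{Jd}+2^{-d-1}b(\rho_{J+1}).
\]
Since $b(\rho_J)\leq b(\frac12)<\infty$, iteration gives $b(1)\leq b(\rho_L)\leq C_02^{Ld}\sum_{j\geq0}2^{-j}$.
\end{proof}

\section{The geometric setting}

Until Section \ref{sec-final} we work in $\C^2$. We say that a function $\varphi$ \emph{supports} $v$ at $x$ if $\varphi(x)=v(x)$ and $\varphi\leq v$ near $x$. A continuous function in the plane that is supported at each point by a smooth function with positive Laplacian there satisfies the local submean inequality, and so is subharmonic. We use this together with the formula
\begin{equation}\label{exp}
\Delta e^{\lambda\varphi}=\lambda e^{\lambda\varphi}\left(\Delta\varphi+\lambda|\nabla\varphi|^2\right).
\end{equation}

\subsection{A circle of directions}

Write points of $\C^2$ as $x+iy$ with $x,y\in\R^2$. Let $D_\R\subset\PP^1$ be the circle of lines spanned by real vectors.

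\begin{proposition}\label{prop-circle}
There is a $D_\R$-subharmonic function on $\{|x|<1,\ |y|<1\}$ that is continuous on every $D_\R$-line and is not locally bounded above.
\end{proposition}

\begin{proof}
Let $\Lambda\geq1$, $e=(\cos\theta,\sin\theta)$ and $e'=(-\sin\theta,\cos\theta)$. For $|x|\leq1$, $|y|\leq2$ set
\[
w(\theta,x,y)=e\cdot x-\Lambda(e\cdot y)^2-\Lambda(e'\cdot y)^4,\qquad W(x,y)=\max_\theta w(\theta,x,y).
\]
Then $W$ is continuous, $W(x,0)=|x|$, and $W(x,y)>0$ implies $|y|<2\Lambda^{-1/4}$.

We claim that $e^{\lambda W}$ is $D_\R$-subharmonic for large $\lambda$. Choose $\gamma>0$ with $\gamma|\partial_\theta^2w|\leq1$. Fix an interior point $(x,y)$, a maximizing angle $\theta$, and a real unit vector $v=ae+be'$. On the line through $x+iy$ with direction $v$, the function $W$ is supported at $s=t=0$ by
\[
\varphi(s,t)=w(\theta+\gamma bs,\ x+sv,\ y+tv).
\]
Since $\partial_\theta w=0$ at the maximum, we have at $s=t=0$
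\begin{align*}
|\nabla\varphi|^2&=G_1\equiv a^2+\left(2\Lambda a\,(e\cdot y)+4\Lambda b\,(e'\cdot y)^3\right)^2,\\
\Delta\varphi&=2\gamma b^2+\gamma^2b^2\partial_\theta^2w-2\Lambda a^2-12\Lambda b^2(e'\cdot y)^2\\
&\geq G_2\equiv\gamma b^2-2\Lambda a^2-12\Lambda b^2(e'\cdot y)^2 .
\end{align*}
The functions $G_1$ and $G_2$ are continuous on the compact set of all $(\theta,v,y)$. If $G_1=0$, then $a=0$, $b^2=1$ and $e'\cdot y=0$, so $G_2=\gamma>0$. Hence $G_2+\lambda G_1>0$ everywhere for large $\lambda$, and the claim follows from (\ref{exp}).

Let $U_j=(e^{\lambda W}-1)^+$, with $\Lambda$ so large that $U_j=0$ for $|y|\geq8^{-j}$ and with a corresponding $\lambda$. Put $y_j=(2^{-j},4^{-j})$ and
\[
u(x+iy)=\sum_{j\geq1}c_jU_j(x,y-y_j),\qquad c_j>0 .
\]
The imaginary parts of the points of a $D_\R$-line form a straight line in $\R^2$. If that line met infinitely many of the discs $B(y_j,8^{-j})$, it would pass through the origin. But a line through the origin is at distance at least $4^{-j}$ from $y_j$ for all large $j$. So on each $D_\R$-line the sum has finitely many nonzero terms, and it is continuous and subharmonic there. If $c_j$ grows fast enough, $u$ is unbounded near the point $x=(\frac12,0)$, $y=0$.
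\end{proof}

\subsection{Four directions}

A \emph{continuum} will mean a compact connected set with more than one point. We use two known facts.
\begin{itemize}
\item Every nonempty relatively open subset of a continuum contains a continuum \cite[Chapter V]{Na}.
\item If $K,L\subset\C$ are continua, and some $\alpha\in K-K$ and $\beta\in L-L$ are linearly independent over $\R$, then $K+L$ has nonempty interior \cite[Theorem 4]{BaJaJa}.
\end{itemize}

\begin{lemma}\label{lem-triod}
Let $E\subset\C$ be closed. For each $j$ let $\eta_j^1,\eta_j^2,\eta_j^3$ be polygonal paths in $\C\setminus E$ with a common initial point. Suppose that $\eta_j^p\to L^p\subset E$ in the Hausdorff metric, where $L^p$ is compact, $p=1,2,3$. Then one of the sets $L^p$ is contained in the union of the other two.
\end{lemma}

\begin{proof}
Otherwise there are disjoint closed discs $Q^1,Q^2,Q^3$ such that $Q^p$ is centered at a point of $L^p$ and misses the other two sets. For large $j$ the path $\eta_j^p$ meets $Q^p$ and misses the other two discs. In particular the common initial point lies in none of the discs. Stop each path when it first meets its disc, and let $Y_j$ be the union of the three stopped paths.

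Each $Y_j$ is connected and has positive distance from $E$, while $\sup_{Y_j}\dist(\cdot,E)\to0$. So we can select three of the $Y_j$ that are pairwise disjoint. Join their nine endpoints to the centers of the discs by radii. The result is a plane graph in which contracting the three sets $Y_j$ produces $K_{3,3}$. This is impossible.
\end{proof}

\begin{proposition}\label{prop-four}
Let $\tau\in\C\setminus\R$, and let $D$ consist of the kernels of
\[
\pi_1(z,w)=z,\quad\pi_2(z,w)=w,\quad\pi_3(z,w)=z+w,\quad\pi_4(z,w)=z+\tau w .
\]
If $u\geq0$ is continuous and subharmonic on every $D$-line, then $u$ is locally bounded.
\end{proposition}

\begin{proof}
Let $S$ be the set of points having no neighborhood on which $u$ is bounded. It is closed in $\Omega$. Suppose that $S\neq\emptyset$.

\emph{Step 1: a bound on the lines through $S$.} For small $r>0$ and $x$ near a fixed point of $S$, let $m(x)$ be the supremum of $u$ on the four open discs $\{x+v:v\in\ell,\ |v|<r\}$, $\ell\in D$. Then $m$ is finite. It is also lower semicontinuous. Indeed, let $u(x+v)>t$ with $v\in\ell$, $|v|<r$, and take another line $\ell'\in D$. For $x'$ near $x$, the line $x'+\ell$ meets $x+v+\ell'$ at a point near $x+v$. At that point $u>t$, by continuity on $x+v+\ell'$.

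By Baire's theorem, $m$ is bounded by some $T$ on a nonempty relatively open subset of $S$. Take a closed bidisc $Q$ of small diameter, less than $r$, centered at a point of that subset. After a translation and a dilation we have $0\in S$, $Q=\{|z|\leq1,|w|\leq1\}\subset\Omega$, and
\begin{equation}\label{star}
y\in Q\ \text{ and }\ \pi_p(y)\in\pi_p(S\cap Q)\text{ for some }p\quad\Longrightarrow\quad u(y)\leq T .
\end{equation}

\emph{Step 2: $S$ contains a product of continua.} Choose $(z_j,w_j)\to0$ with $|z_j|,|w_j|<\frac18$ and $u(z_j,w_j)>T+j$. For a continuous subharmonic function on the unit disc, no component of a strict superlevel set is relatively compact. Hence there is a polygonal path $\gamma_j$ in $\{|z|\leq\frac12\}$, from $z_j$ to the circle $|z|=\frac12$, on which $u(\cdot,w_j)>T+j$. Passing to a subsequence, $\gamma_j$ converges to a continuum $K$.

Let $Z$ be a countable dense subset of $K$. For $a\in Z$ choose $a_j\in\gamma_j$ with $a_j\to a$, and a polygonal path from $w_j$ to the circle $|w|=\frac12$ on which $u(a_j,\cdot)>T+j$. For $\rho\in\{\frac18,\frac14,\frac12\}$ let $\eta_{a,j}^\rho$ be this path stopped when it first meets $|w|=\rho$. After a diagonal selection, $\eta_{a,j}^\rho$ converges for all $a$ and $\rho$ to a continuum $L_a^\rho$. These continua increase with $\rho$, and
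\[
0\in L_a^\rho,\qquad\max_{L_a^\rho}|w|=\rho,\qquad\{a\}\times L_a^\rho\subset S\cap Q .
\]
By (\ref{star}), the paths avoid the compact set $E=\pi_2(S\cap Q)$, which contains their limits. So Lemma \ref{lem-triod} applies to any three of the $L_a^\rho$.

We claim that there are continua $L'$ and $L''$ such that every $L_a^{1/2}$ contains one of them. Suppose first that among the $L_a^\rho$ with $\rho\leq\frac14$ there are two, $A$ and $A'$, neither of which contains the other. No $L_a^{1/2}$ is contained in $A\cup A'$. By the lemma, every $L_a^{1/2}$ therefore contains $A\setminus A'$ or $A'\setminus A$, and each of these two sets contains a continuum. In the remaining case, any two of the $L_a^\rho$ with $\rho\leq\frac14$ are nested. Fixing $a_0\in Z$, we then have $L_{a_0}^{1/8}\subset L_a^{1/4}\subset L_a^{1/2}$ for all $a$. This proves the claim.

The closed sets $\{a\in K:\{a\}\times L'\subset S\}$ and $\{a\in K:\{a\}\times L''\subset S\}$ cover $Z$, and hence $K$. One of them has nonempty interior in $K$, so it contains a continuum $K'$. Thus $K'\times L\subset S\cap\frac12Q$, where $L=L'$ or $L''$.

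\emph{Step 3: the other two directions.} Take nonzero $\alpha\in K'-K'$ and $\beta\in L-L$. Since $\tau\notin\R$, at least one of $\beta$ and $\tau\beta$ is linearly independent of $\alpha$ over $\R$. So one of the sets
\[
\pi_3(K'\times L)=K'+L,\qquad\pi_4(K'\times L)=K'+\tau L
\]
has an interior point, which is the image of some $y\in K'\times L$. By (\ref{star}), $u\leq T$ in a neighborhood of $y$. This contradicts $y\in S$.
\end{proof}

\subsection{Thinning a superlevel set}\label{sec-thin}

Fix a finite set $D=\{\ell_1,\dots,\ell_m\}\subset\PP^1$, $m\geq2$. Let $\pi_p:\C^2\to\C$ be a linear functional of norm $1$ with kernel $\ell_p$, and let $B$ be the open unit ball of $\C^2$.

Let $\NN$ be the class of continuous functions $w$, each defined near $\overline B$, with the following property. There is a constant $M$ such that, at every point $x$ of some neighborhood of $\overline B$, the function $w$ is supported by a smooth $\varphi$ with
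\[
\|\nabla^2\varphi(x)\|\leq M,\qquad\left\|d\varphi(x)|_{\ell_p}\right\|\geq1/M\quad\text{for }1\leq p\leq m .
\]
By (\ref{exp}), if $w\in\NN$ then $e^{\lambda w}$ is $D$-subharmonic in $B$ for large $\lambda$. We write $\{w>0\}$ for the set of points of $\overline B$ where $w$ is positive, and we let $\NN_+$ consist of those $w\in\NN$ for which this set meets $\frac12B$.

The first lemma removes a critical point along a line whenever the second derivative there is positive in one direction.

\begin{lemma}\label{lem-lift}
Let $v$ be continuous in an open set containing $\overline B$. Suppose that at each point $x$ of that set $v$ is supported by a smooth $\varphi$ such that either
\begin{enumerate}
\item $d\varphi(x)|_{\ell_p}\neq0$ for all $p$, or
\item $d\varphi(x)|_{\ell_q}=0$ for exactly one $q$, and $\partial_X^2\varphi(x)>0$ for some $X\in\ell_q$.
\end{enumerate}
Then for every $\varepsilon>0$ there is $w\in\NN$ with $v\leq w\leq v+\varepsilon$.
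\end{lemma}

\begin{proof}
Fix $x\in\overline B$, and put $X=0$ in case (1). Subtract from $\varphi$ a small positive multiple of $|\cdot-x|^2$. We can then choose a closed ball $Q_x$ centered at $x$ such that $\varphi\leq v$ on $Q_x$, $\varphi<v$ on $\partial Q_x$, and the nonvanishing and positivity conditions valid at $x$ hold on all of $Q_x$. Set
\[
\psi_x=\varphi+s\left(1+|\partial_X\varphi|\right).
\]
For small $s>0$ we have $\psi_x(x)>v(x)$, $\psi_x<v$ on $\partial Q_x$, and $\psi_x\leq v+\varepsilon$ on $Q_x$.

At an interior point $y$ of $Q_x$, the function $\psi_x$ is supported by $\varphi+s\pm s\partial_X\varphi$, with the sign chosen so that $\pm\partial_X\varphi(y)\geq0$. On each line $\ell_p$ where $d\varphi(x)$ does not vanish, the differential of this function is bounded away from zero if $s$ is small. On the exceptional line $\ell_q$ of case (2), its derivative in the direction $X$ satisfies
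\[
\left|\partial_X\varphi(y)\pm s\partial_X^2\varphi(y)\right|\geq s\min_{Q_x}\partial_X^2\varphi>0 .
\]
Its second derivatives are bounded on $Q_x$.

Let $v_x=\max(v,\psi_x)$ on $Q_x$ and $v_x=v$ elsewhere. This function is continuous. Finitely many of the open sets $\{v_x>v\}$ cover $\overline B$; let $w$ be the maximum of the corresponding $v_x$. Near $\overline B$ we have $w>v$. So at each point there, $w$ is supported by one of finitely many $\psi_x$, at an interior point of $Q_x$. Hence $w\in\NN$.
\end{proof}

For $R>0$ and $c\in\C$ consider the square grid
\[
\Gamma(R,c)=\{\zeta\in\C:\operatorname{Re}(\zeta-c)\in R\mathbb Z\ \text{ or }\ \operatorname{Im}(\zeta-c)\in R\mathbb Z\},
\]
and let $\Gamma^\delta$ denote the $\delta$-neighborhood of a grid $\Gamma$.

\begin{lemma}\label{lem-thin}
Let $w\in\NN_+$ and $1\leq p\leq m$. There is $R_0>0$ such that for every grid $\Gamma=\Gamma(R,c)$ with $R\leq R_0$, and every $\delta>0$, there is $w'\in\NN_+$ with
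\[
\{w'>0\}\subset\{w>0\}\cap\pi_p^{-1}(\Gamma^\delta).
\]
\end{lemma}

\begin{proof}
For $q\neq p$ let $X_q,Y_q\in\ell_q$ be defined by $\pi_p(X_q)=1$ and $\pi_p(Y_q)=i$. Enlarging $M$, we may assume that the functions $\varphi$ supporting $w$ satisfy, at the point of contact,
\begin{equation}\label{XY}
|\partial_{X_q}^2\varphi|,\ |\partial_{Y_q}^2\varphi|\leq M,\qquad\max\left(|\partial_{X_q}\varphi|,|\partial_{Y_q}\varphi|\right)\geq1/M .
\end{equation}
Choose $\varepsilon>0$ and a ball $B'\subset\frac12B$ on which $w>\varepsilon$. Take $R_0$ so small that $4M^2R_0\leq1$, $3MR_0^2\leq\varepsilon$, and $\pi_p(B')$ meets every grid with $R\leq R_0$. Given $\Gamma$ and $\delta$, choose $\Lambda$ and then $\sigma>0$ so that
\begin{equation}\label{params}
\Lambda\delta^2>\max_{\overline B}w,\qquad MR\sigma+\Lambda\sigma^2<\frac1{8\Lambda M^2}.
\end{equation}

Write $\|s\|=\dist(s,R\mathbb Z)$. Mollify the $R$-periodic extension of $-Ms(R-s)$, $0\leq s\leq R$, and add a constant. This gives a smooth periodic function $g$ with
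\[
|g'|\leq MR,\qquad|g(s)|\leq MR\|s\|,\qquad g''(s)=2M\ \text{ if }\|s\|\geq\sigma .
\]
With $\pi_p-c=s+it$, define
\[
v=w+\max(h_1,h_2),\qquad h_1=g(s)-\Lambda\|t\|^2,\quad h_2=g(t)-\Lambda\|s\|^2 .
\]

We check that $v$ satisfies the hypothesis of Lemma \ref{lem-lift}. By symmetry it suffices to consider a point where $h_1\geq h_2$. There $v$ is supported by $\Phi=\varphi+g(s)-\Lambda(t-t_0)^2$, where $t_0$ is a point of $R\mathbb Z$ nearest to $t$. We have $d\Phi|_{\ell_p}=d\varphi|_{\ell_p}\neq0$. Since two distinct lines span $\C^2$, the differential $d\Phi$ vanishes on at most one $\ell_q$. Suppose that it does. Then $|\partial_{X_q}\varphi|=|g'(s)|\leq MR<1/M$, so (\ref{XY}) gives
\[
2\Lambda\|t\|=|\partial_{Y_q}\varphi|\geq1/M .
\]
If $\|s\|<\sigma$, it would follow that
\[
h_2-h_1\geq\left(\Lambda\|t\|-MR\right)\|t\|-MR\sigma-\Lambda\sigma^2\geq\frac1{8\Lambda M^2}-MR\sigma-\Lambda\sigma^2>0,
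\]
contrary to $h_1\geq h_2$. Therefore $\|s\|\geq\sigma$, and $\partial_{X_q}^2\Phi\geq2M-M>0$, as required.

Lemma \ref{lem-lift}, followed by subtraction of a constant, gives $w'\in\NN$ with
\[
v-\tfrac23\varepsilon\leq w'\leq v-\tfrac13\varepsilon .
\]
Since $|g|\leq\varepsilon/3$, we have $w'\leq w-\Lambda\dist(\pi_p,\Gamma)^2$, and the stated inclusion follows from (\ref{params}). On $\pi_p^{-1}(\Gamma)$ we have $w'\geq w-\varepsilon$, so $w'$ is positive somewhere in $B'$.
\end{proof}

\subsection{Proof of the geometric theorems}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{th-dim}]
A set of dimension greater than $2n-3$ has positive measure for the gauge $h$, so we assume only the latter. Embed $\PP^{n-1}$ smoothly in a Euclidean space. By (\ref{frostman}), there is a probability measure $\mu$ on $D$ that gives mass at most $Ch(\delta)$ to balls of small radius $\delta$.

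Regard complex lines as real planes, so that $k=2$ and $N=2n$. For a unit vector $\xi$, the set $\{\ell:|\xi_\ell|\leq\delta\}$ lies within distance $C\delta$ of a projective hyperplane, which has real dimension $2n-4$. It is therefore covered by $C\delta^{4-2n}$ balls of radius $\delta$, uniformly in $\xi$. Hence $\omega(\delta)\leq C\delta\left(\ln\frac1\delta\right)^{-\sigma}$ for small $\delta$. The series in Definition \ref{def-adm} converges by comparison with $\sum j^{1-\sigma}$, and (1) follows from Theorem \ref{th-abs}.

For (2), regard the function of Proposition \ref{prop-circle} as a function of $(z_1,z_2)$ in $\C^n$. If $\operatorname{Im}z_1\bar z_2=0$, then $(z_1,z_2)$ is a complex multiple of a real vector. So each $D$-line projects onto a $D_\R$-line or a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-four}]
Linear changes of coordinates act on $\PP^1$ by M\"obius transformations. If $D$ lies in a circle, we may therefore assume $D\subset D_\R$, and (1) fails by Proposition \ref{prop-circle}. Otherwise we may assume that $D$ contains the four lines of Proposition \ref{prop-four}. As before it suffices to treat $u\geq0$, and (1) follows from that proposition and Lemma \ref{lem-meas}(3).

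We prove the last assertion by induction on $n$. The set $D_2$ consists of the lines spanned by $e_1$, $e_2$, $e_1+e_2$ and $e_1+ie_2$, which do not lie on a circle. Let $n\geq3$ and let $e$ be one of these four vectors. The set $D_{n-1}$ associated with the basis $e,e_3,\dots,e_n$ is contained in $D_n$. By induction, $u\geq0$ is upper semicontinuous on every translate of the span of this basis. Working in a small polydisc, centered at $0$ say, put
\[
u_0(z_1,z_2)=\max_{|z_3|,\dots,|z_n|\leq r}u(z_1,\dots,z_n).
\]
On each line in $\C^2$ with direction $e$, this function is finite and upper semicontinuous by compactness. It is also a supremum of continuous subharmonic functions on that line, so it is continuous and subharmonic there. By the case $n=2$ it is locally bounded. Hence so is $u$, and Lemma \ref{lem-meas}(3) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-finite}]
Composing with the projection $\C^n\to\C^2$ reduces the theorem to $n=2$. Adding directions if necessary, we use the notation of Section \ref{sec-thin}. Let $w_0$ be a real linear function that vanishes identically on none of the $\ell_p$, so that $w_0\in\NN_+$. We construct inductively functions $w_j\in\NN_+$, continuous $D$-subharmonic functions $U_j$, and points $x_j\in\frac12B$.

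At stage $j\geq1$, start with the pair $(a,b)=(w_{j-1},w_{j-1})$ and do the following for $p=1,\dots,m$ in turn. Choose $R$ small enough for Lemma \ref{lem-thin} to apply to both $a$ and $b$. Choose $c$ so that $\Gamma=\Gamma(R,c)$ misses the points $\pi_p(x_k)$, $k<j$, and let $\tilde\Gamma=\Gamma(R,c+\frac{1+i}2R)$. The set $Z=\Gamma\cap\tilde\Gamma\cap\{|\zeta|\leq2\}$ is finite, and for $\gamma>0$ the function
\[
f_{j,p}(\zeta)=\gamma\sum_{\zeta'\in Z}\ln\frac{|\zeta-\zeta'|}3
\]
is subharmonic and nonpositive on the unit disc. Fix $\gamma$ so small that
\begin{equation}\label{small}
f_{j,p}(\pi_p(x_k))\geq-2^{-j}/m\qquad\text{for }k<j .
\end{equation}
For small $\delta$, every point of the unit disc lying in both $G_{j,p}=\Gamma^\delta$ and $\tilde G_{j,p}=\tilde\Gamma^\delta$ is within $2\delta$ of $Z$. So we can fix $\delta$ such that
\begin{equation}\label{large}
f_{j,p}\leq-\max_{\overline B}U_k\quad\text{on }G_{j,p}\cap\tilde G_{j,p}\cap\{|\zeta|<1\},\qquad\text{for }k<j .
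\end{equation}
Now replace $a$ and $b$ by the functions that Lemma \ref{lem-thin} provides for this $\delta$ and the grids $\Gamma$ and $\tilde\Gamma$ respectively.

After the $m$ steps put $w_j=a$ and choose $x_j\in\frac12B$ with $b(x_j)>0$. Let $U_j=C(e^{\lambda b}-1)$, with $\lambda$ and $C$ so large that $U_j$ is $D$-subharmonic in $B$ and $U_j(x_j)\geq j+1$. For every $p$ we then have
\begin{equation}\label{nest}
\begin{split}
\{w_j>0\}&\subset\{w_{j-1}>0\}\cap\pi_p^{-1}(G_{j,p}),\\
\{U_j>0\}&\subset\{w_{j-1}>0\}\cap\pi_p^{-1}(\tilde G_{j,p}).
\end{split}
\end{equation}

When all stages are complete, define on $B$
\[
u_k=\Big(U_k+\sum_{j>k}\sum_{p=1}^mf_{j,p}\circ\pi_p\Big)^+,\qquad u=\sum_{k\geq1}u_k .
\]
The double series is a decreasing limit of plurisubharmonic functions, so each $u_k$ is $D$-subharmonic. Moreover $\{u_k>0\}\subset\{U_k>0\}$, and $u_k(x_k)\geq k$ by (\ref{small}).

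We claim that a $D$-line $\{\pi_p=\zeta\}$ meets at most two of the sets $\{u_k>0\}$. Suppose it meets those with indices $k<j<l$. By (\ref{nest}), meeting $\{U_j>0\}$ gives $\zeta\in\tilde G_{j,p}$, and meeting $\{U_l>0\}\subset\{w_j>0\}$ gives $\zeta\in G_{j,p}$. By (\ref{large}), $u_k$ then vanishes on the whole line, a contradiction.

Thus on every $D$-line $u$ is the sum of at most two subharmonic functions, so $u$ is finite and $D$-subharmonic. Since $u(x_k)\geq k$ and $x_k\in\frac12B$, it is not locally bounded above.
\end{proof}

\end{document}
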